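# Additive bases with sublogarithmic representation function

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős proved in the 1950s that there is an additive basis of order two in which every integer $n$ has $O(\log n)$ representations, and asked whether the logarithm is necessary. The assertion that it is necessary is a strong form of the Erdős–Turán conjecture. We disprove it: for every $\varepsilon>0$ there is a basis in which every large $n$ has at most $(\log n)^{2/3+\varepsilon}$ representations.

## 1. Introduction

Let $\mathbb N=\{0,1,2,\dots\}$. For $A\subseteq\mathbb N$, let $r_A(n)$ be the number of pairs $(a,a')\in A^2$ with $a+a'=n$.

Erdős and Turán [9] conjectured that if $r_A(n)>0$ for all large $n$, then $r_A$ is unbounded. In the other direction, Erdős [5, 6] used a random set to obtain $r_A(n)\asymp\log n$. He asked [6, p. 132] whether $r_A(n)>0$ for all large $n$ always forces

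$$\limsup_{n\to\infty}\frac{r_A(n)}{\log n}>0. \tag{1}$$

Táfula [15] recently gave a probabilistic heuristic for (1), and conjectured that the limit superior is at least $1$.

To our knowledge, $O(\log n)$ has remained the best upper bound known for any basis. Better bounds are known for weaker problems:

- Ruzsa [14] constructed a basis with $r_A$ bounded in mean square.
- Chen [3] constructed a basis with $r_A(n)=2$ on a set of density one.
- Finite cyclic groups have bases with bounded representation function [14]. Ding, Sun and Zhao [4] obtain the bound $128$.

We improve Erdős's bound by a power of the logarithm.

**Theorem.** *Let $2/3\le\theta<1$ and $\varepsilon>0$. There is a set $A\subseteq\mathbb N$ with $A+A=\mathbb N$ such that, for all sufficiently large $n$,*

$$(\log n)^{\theta}\le r_A(n)\le(\log n)^{\theta+\varepsilon}.$$

*In particular, (1) is false, and so is Táfula's conjecture.*

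The theorem does not decide whether $r_A$ can be bounded.

### The method

In a random set, $r_A(n)$ has Poisson tails, and a union bound over $n$ costs a factor $\log n$. The key idea of the random algebraic method of Bukh [1] and Bukh–Conlon [2] is that polynomial equations have no such tails: a finite solution set has size bounded by the complexity of the equations. We use a form of this idea in which random coefficients make all the relevant solution sets finite.

Our integers have about $j$ large digits, each of about $j^2$ bits, so $\log n\approx j^3$. The large digits are constrained algebraically, and only the remaining information is chosen by independent coin tosses. As $n$ varies, only about $\exp(j^2)$ different random experiments occur. The union bound therefore costs about $j^2$ instead of $j^3$.

There are three difficulties.

1. Using a separate modular basis in each digit, as Jain, Pham, Sawhney and Zakharov do in [11], costs a constant factor per digit. We merge the digits into a few large finite fields. The merging is slow enough that Bézout's theorem controls sums from consecutive scales (Section 3).
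2. There are exponentially many carry patterns. Weights on a high-dimensional simplex reduce the number that matter to about $j$ (Sections 4 and 5).
3. Sums from distant scales have only a weak algebraic bound. A random hash function turns it into a strong one (Section 9).

**Conventions.** Fix $\theta$ and $0<\varepsilon<1/100$. We prove the theorem with $4\varepsilon$ in place of $\varepsilon$. Implied constants may depend on $\theta$ and $\varepsilon$. For subsets $X,Y$ of a finite abelian group, put

$$\operatorname{mult}(X,Y)=\max_v\#\{(x,y)\in X\times Y:x+y=v\}.$$

Residues modulo $m$ are identified with $0,\dots,m-1$.

## 2. A probabilistic lemma

**Lemma 1.** *Select the vertices $v$ of a finite multigraph independently, with probabilities $\pi_v$. Loops are allowed. Call an edge selected if all its endpoints are. Let $Y$ be the number of selected edges, and let $\mu=\mathbb EY$.*

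*(a) For an integer $t\ge1$, the probability that there are $t$ vertex-disjoint selected edges is at most $\mu^t/t!$. This is at most $\exp(-t)$ if $t\ge8\mu$. If there are no $t$ such edges, and each vertex lies in at most $\Delta$ selected edges, then $Y\le2\Delta t$.*

*(b) Suppose there are no loops, at most $\Delta$ edges join any two vertices, and $\sum_{\text{edges }uv}\pi_v\le\Delta$ for every $u$. Then $\mathbb P(Y\le\mu/2)\le\exp(-\mu/(24\Delta))$.*

*Proof.* Part (a) is the disjointness lemma of Erdős and Tetali [8]. Take a union bound over sets of $t$ disjoint edges, and for the last assertion take a maximal disjoint family.

For (b), Janson's inequality [12, Theorem 2.14] gives the bound $\exp(-\mu^2/(8\bar\Delta))$. Here $\bar\Delta$ is the expected number of ordered pairs of intersecting selected edges, including equal ones. The hypotheses give $\bar\Delta\le3\Delta\mu$. ∎

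Taking one loop at each vertex shows that (a) also applies to sums of independent indicators.

## 3. The algebraic digits

A *quadratic map* $Q:\mathbb F^m\to\mathbb F^m$ is an $m$-tuple of quadratic forms. It is *nondegenerate* if its only zero over $\overline{\mathbb F}$ is the origin. We use three standard facts.

**(Q1)** If $Q+Q'$ is nondegenerate, then the graphs of $Q$ and $Q'$ have $\operatorname{mult}\le2^m$. Indeed, the system $Q(x)+Q'(u-x)=v$ has no solution at infinity. It therefore has finitely many solutions, and at most $2^m$ by Bézout's theorem.

**(Q2)** If $Q$ is nondegenerate and $Q'$ is arbitrary, then $\lambda Q+Q'$ is degenerate for at most $m2^{m-1}$ scalars $\lambda$. Indeed, degeneracy is the vanishing of the resultant, a homogeneous polynomial of degree $m2^{m-1}$ in the coefficients [13, Chapter IX, §3].

**(Q3)** If $R$ is a product of finite extensions of a finite field $\mathbb F$, and $c\in R^\times$, then $x\mapsto cx^2$ is nondegenerate over $\mathbb F$. Indeed, $R\otimes\overline{\mathbb F}$ is a product of fields.

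The next lemma is Ruzsa's three-parabola construction [14].

**Lemma 2.** *Every finite field $\mathbb F$ of odd order greater than $7$ has a set $C\subseteq\mathbb F^\times$ with $|C|\le3$ such that $P=\{(x,cx^2):x\in\mathbb F,\ c\in C\}$ satisfies $P+P=\mathbb F^2$ and $\operatorname{mult}(P,P)\le18$.*

*Proof.* The conic $s^2+t^2=1$ has at most $|\mathbb F|+1$ points. So $1-t^2$ is a nonsquare for at least $(|\mathbb F|-3)/2>2$ values of $t$. Choose one with $t\ne\pm2$, and put $C=\{1,(1+t)^{-1},(1-t)^{-1}\}$. Then $a+b\ne0$ for all $a,b\in C$, and

$$ax^2+b(u-x)^2=(a+b)\Big(x-\frac{bu}{a+b}\Big)^2+\frac{ab}{a+b}u^2.$$

This gives the multiplicity bound. The pairs $(1,1)$ and $((1+t)^{-1},(1-t)^{-1})$ both have $ab/(a+b)=1/2$, while their values of $a+b$ differ by a nonsquare factor. Together they represent every point. ∎

Fix an integer $K\ge2$ with $\eta:=\log18/\log K\le\varepsilon^2/4$. We write a point $(x,y)\in\mathbb F_p^t\times\mathbb F_p^t$ in the order $(x_1,y_1,\dots,x_t,y_t)$. Let $L=\mathbb F_p\times\{0\}$, the graph of the zero map.

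**Lemma 3.** *Let $T\ge10$, and let $p\ge\exp(T^2)$ be prime. There are sets $\Gamma_t\subseteq\mathbb F_p^{2t}$ for $0\le t\le T$, with $\Gamma_0$ a point and $\Gamma_1$ as in Lemma 2, such that the following hold for $1\le t\le T$.*

*(a) $\Gamma_t+\Gamma_t=\mathbb F_p^{2t}$, and $\operatorname{mult}(\Gamma_t,\Gamma_t)\le\min(18t^\eta,18^t)$.*

*(b) $\operatorname{mult}(\Gamma_t,\Gamma_{t-1}\times\Gamma_1)\ll t^\eta$. In the representations of a point $v$ counted here, the last two coordinates of the second summand lie in a set of size $O(1)$ determined by the last $4K^2$ coordinates of $v$ (all of them, if there are fewer).*

*(c) $\operatorname{mult}(\Gamma_t,Y)\le18^t$ if $Y=L^t$, or if $Y=\Gamma_{u-1}\times\Gamma_1\times L^{t-u}$ with $1\le u\le t$.*

*Proof.* Let $\mathbb K_h$ be the field of order $p^{K^h}$. Fix $\mathbb K_h$-linear identifications $\mathbb K_{h+1}\cong\mathbb K_h^K$. These identify $\mathbb K_h$ with $\mathbb F_p^{K^h}$, compatibly with all smaller fields in the tower. For each $h$ and $m$, also fix a $\mathbb K_h$-linear identification of $\mathbb K_h^m$ with the extension of $\mathbb K_h$ of degree $m$.

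Define cut points

$$b_0(t)=t,\qquad b_h(t)=K^h\left\lfloor\frac{\max(0,t-K^{h-1})}{K^h}\right\rfloor\quad(h\ge1).$$

They are nonincreasing in $h$, vanish when $K^h>t$, and satisfy $t-b_h(t)<2K^h$. Both endpoints of the block $(b_{h+1}(t),b_h(t)]$ are multiples of $K^h$. If this block is nonempty, our identifications make its coordinates into a field extension of $\mathbb K_h$. Thus $\mathbb F_p^t$ becomes a product $R_t$ of at most $\min(t,1+\log_Kt)$ fields.

Let $C_t\subseteq R_t^\times$ be the product of the sets given by Lemma 2 for these fields. Put

$$\Gamma_t=\{(x,\lambda_tcx^2):x\in R_t,\ c\in C_t\},$$

where $\lambda_t\in\mathbb F_p^\times$ and $\lambda_1=1$. Lemma 2 gives (a) for any choice of $\lambda_t$. Parts (b) and (c) are immediate for $t=1$. Suppose that $t\ge2$ and the earlier scalars are fixed, and choose $\lambda_t$ uniformly at random.

Each of the $t+1$ sets $Y$ in (c) is already defined. Like $\Gamma_t$, it is a union of at most $3^t$ graphs of quadratic maps over $\mathbb F_p$. By (Q1)–(Q3), part (c) holds for all but $(t+1)9^tt2^t$ values of $\lambda_t$.

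For (b), note that $b_h(t)\ne b_h(t-1)$ with $h\ge1$ forces $t\equiv K^{h-1}\pmod{K^h}$. This happens for at most one $h\ge1$. Omit that index, if it exists, and split $(0,t]$ at the remaining cut points. The pieces have the form $(b_{h'}(t),b_h(t)]$ with $h'\in\{h+1,h+2\}$. Both $R_t$ and $R_{t-1}\times\mathbb F_p$ are direct products over these pieces. The nonempty pieces are of two kinds.

- If $h\ge1$ and $h'=h+1$, the piece is the same field in both algebras. We regard it as one-dimensional over that field.
- There are at most two other pieces. On each, both algebras are products of extensions of $\mathbb K_h$, with the same underlying $\mathbb K_h$-vector space, of dimension at most $2K^2$.

Apply (Q1)–(Q3) on each piece over the indicated field. This excludes at most $9^tt2^t$ further values of $\lambda_t$. For all other values,

$$\operatorname{mult}(\Gamma_t,\Gamma_{t-1}\times\Gamma_1)\le3\cdot9^{1+\log_Kt}\cdot2^{1+\log_Kt+4K^2}\ll t^\eta.$$

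The piece containing $t$ has length at most $2K^2$. The equations on it involve only the corresponding coordinates of $v$, and have at most $18^{2K^2}$ solutions. This proves the second assertion of (b).

In total at most $t(t+2)18^t<p-1$ values are excluded, so a suitable $\lambda_t$ exists. ∎

We now let the prime grow. Put $T_0=0$, $T_1=10$, and $T_{k+1}=\lceil T_k^{1+\varepsilon}\rceil$ for $k\ge1$. For each $k\ge1$, choose a prime in $[\exp(T_k^2),2\exp(T_k^2)]$, and let $\Gamma^{(k)}_t$ be the sets of Lemma 3 for it. Denote this prime by $p_j$ for every $j\in(T_{k-1},T_k]$. The sequence $p_j$ is nondecreasing, and

$$j^2\le\log p_j\ll j^{2+2\varepsilon}. \tag{2}$$

Let $V_j=\prod_{i\le j}\mathbb F_{p_i}^2$. For $j=T_{k-1}+t\le T_k$ with $t\ge1$, define

$$X_j^-=\Big(\prod_{l<k}\Gamma^{(l)}_{T_l-T_{l-1}}\Big)\times\Gamma^{(k)}_{t-1}\subseteq V_{j-1},\qquad P_j=\Gamma_1^{(k)},\qquad X_j=X_j^-\times P_j.$$

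We write $x=(x^-,x^+)$ accordingly for $x\in X_j$.

**Proposition 4.** *For all large $j$:*

**(X1)** *$X_j+X_j=V_j$ and $\operatorname{mult}(X_j,X_j)\le j^\varepsilon$.*

**(X2)** *$\operatorname{mult}(X_{j+1}^-,X_j)\le j^\varepsilon$. If $x'\in X_j$ and $v-x'\in X_{j+1}^-$, then $x'^+$ lies in a set of size $O(1)$ determined by the last $4K^2$ coordinates of $v$.*

**(X3)** *$\operatorname{mult}(X_j,X_i\times L^{j-i})\le18^j$ for $1\le i<j$, each $L$ being taken over the appropriate field.*

**(X4)** *$|P_j|\le3p_j$ and $\operatorname{mult}(P_j,P_j)\le18$. At most six points of $P_j$ have any given second coordinate.*

*Proof.* Apply Lemma 3 for each prime and multiply the bounds. For (X1) and (X2), note that $k\ll\log\log j$ and

$$\sum_{l\le k}\log T_l\le(1+1/\varepsilon)\log T_k\le(2/\varepsilon)\log j+O(1).$$

The product of the bounds is therefore at most $(\log j)^{O(1)}j^{2\eta/\varepsilon}\le j^\varepsilon$. Part (X3) follows from Lemma 3(a) and (c), and (X4) follows from Lemma 2. ∎

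## 4. Weights on a simplex

Put

$$\sigma_i=100i^2,\qquad\ell_i=\sigma_i\lceil\log\sigma_i\rceil,\qquad m_i=2\ell_i+3,\qquad G_j=\prod_{i\le2j}\mathbb Z/m_i\mathbb Z.$$

Then $\sum_i1/\sigma_i<1/50$ and $|G_j|=\exp(O(j\log j))$.

Let $g(k)=4^{-k}\binom{2k}k\le(k+1)^{-1/2}$. Its generating function is $(1-x)^{-1/2}$, so $\sum_{k=0}^wg(k)g(w-k)=1$ for every $w\in\mathbb N$. For a vector $z$ of nonnegative integers, write

$$\nu(z)=\prod_ig(z_i),\qquad s(z)=\sum_i\frac{z_i}{\sigma_i},\qquad\tau(z)=\sum_i\Big(\frac{z_i}{\sigma_i}\Big)^3.$$

For a large absolute constant $C_0$, define the following subsets of $\mathbb N^{2j}$. We also view them as subsets of $G_j$.

$$\begin{aligned}
F_j&=\{f: f_i\le\ell_i\text{ for all }i,\ \ \tau(f)\le120j,\ \ |s(f)-j|\le C_0\},\\
Z_j&=\{z: 2\le z_i\le\ell_i\text{ for all }i,\ \ \tau(z)\le120j,\ \ 2j-2\le s(z)\le2j\},\\
U_j&=\{z: z_i<m_i\text{ for all }i,\ \ s(z)\le2j+2C_0+2\}.
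\end{aligned}$$

A bar over a vector deletes its last two coordinates. Put

$$F_j^*=F_j\cup\{\bar f:f\in F_{j+1}\},\qquad v_j=\frac{(2j)^{2j}}{(2j)!}\prod_{i\le2j}\sigma_i.$$

The definitions give

$$F_j^*+F_j+\{0,1,2\}^{2j}\subseteq U_j\quad\text{(addition in }\mathbb N^{2j}). \tag{3}$$

**Lemma 5.** *For a suitable $C_0$ and all large $j$:*

*(a) $|Z_j|\ge v_j/3$, $|U_j|\ll v_j$, and $|G_j|\ge9^jv_j$.*

*(b) For every $w\in\mathbb Z^{2j}$,*
$$\sum_{f\in F_j^*,\ f'\in F_j,\ f+f'=w}\nu(f)\nu(f')\ll j^{-1/2}.$$

*(c) If $w=z-c$ with $z\in Z_j$ and $c\in\{0,1,2\}^{2j}$, then*
$$\sum_{f,f'\in F_j,\ f+f'=w}\nu(f)\nu(f')\gg j^{-1/2}.$$

*Proof.* (a) Write $d=2j$. The boxes $\prod_i[z_i/\sigma_i,(z_i+1)/\sigma_i)$ with $z\in U_j$ are disjoint and lie in the simplex $\{t\ge0:\sum t_i\le d+2C_0+3\}$. Comparing volumes gives $|U_j|\ll v_j$. The last inequality in (a) follows from $m_i\ge10\sigma_i$ and $d^d/d!\le3^d$.

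Now take $t$ uniformly from $\{t\ge0:\sum t_i\le d\}$. For $0\le u\le d$ we have $\mathbb P(t_i>u)=(1-u/d)^d$, which lies between $1-u$ and $\exp(-u)$. In particular, $\mathbb Et_i^3\le6$. The four events

$$\sum t_i<d-1,\qquad\exists i:\ t_i<2/\sigma_i,\qquad\exists i:\ t_i>\log\sigma_i,\qquad\sum t_i^3>60d$$

therefore have probabilities at most $0.37$, $0.04$, $0.02$ and $0.1$. Outside them, the vector $(\lfloor\sigma_it_i\rfloor)_i$ lies in $Z_j$. It takes each value with probability at most $1/v_j$, so $|Z_j|\ge v_j/3$.

(b), (c) In (b) we may assume that the sum is nonempty. In both cases we then have $w\in\mathbb N^{2j}$, $s(w)\ge j/2$ and $\tau(w)\le1440j$.

Let $\xi_i$ be independent, with $\mathbb P(\xi_i=k)=g(k)g(w_i-k)$ for $0\le k\le w_i$. This is the discrete arcsine law, with mean $w_i/2$ and variance $w_i(w_i+1)/8$. Hence $S=s(\xi)$ has variance comparable to $\sum(w_i/\sigma_i)^2$. By the Cauchy–Schwarz and Hölder inequalities, this is comparable to $j$. The absolute third central moments of the summands $\xi_i/\sigma_i$ add up to at most $\tau(w)$.

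The Berry–Esseen theorem [10, Chapter XVI, §5] now shows that the distribution function of $S$ differs by $O(\tau(w)/(\operatorname{Var}S)^{3/2})=O(j^{-1/2})$ from the normal one with the same mean and variance. These constants are absolute and do not depend on $C_0$.

The sum in (b) is at most $\mathbb P(|S-j|\le C_0)\ll j^{-1/2}$.

In (c) we have $|s(w)-2j|\le3$, and both $\xi$ and $w-\xi$ are coordinatewise at most $z$. So both lie in $F_j$ whenever $|S-s(w)/2|\le C_0-2$. For large $j$, this has probability at least $(c_1(C_0-2)-c_2)j^{-1/2}$, with absolute constants $c_1,c_2>0$. Take $C_0$ large enough. ∎

## 5. Translating the simplex

We next cover $G_j$ economically by translates of $Z_j$, in the spirit of Erdős and Rogers [7]. Here the translations must form a sumset. Given sets $E_j\subseteq G_j$ and $\beta\in G_j$, put

$$\begin{aligned}
\mathcal L_j(\beta)&=\{(e,e')\in E_j\times E_j:\beta-e-e'\in U_j\},\\
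\mathcal L_j^+(\beta)&=\{(e,e')\in E_{j+1}\times E_j:\beta-\bar e-e'\in U_j\}.
\end{aligned}$$

**Lemma 6.** *The sets $E_j$ can be chosen so that, for all large $j$ and all $\beta\in G_j$:*

*(a) Each of $\mathcal L_j(\beta)$ and $\mathcal L_j^+(\beta)$ has at most $j^{1+\varepsilon}$ elements. In each, fixing either member of a pair leaves at most $j^\varepsilon$ choices for the other.*

*(b) At least $j$ pairs $(e,e')\in E_j^2$ satisfy $e\ne e'$ and $\beta-e-e'\in Z_j$.*

*Proof.* Put $\Lambda_j=j\log^2j$ and $u_j=|G_j|/v_j\ge9^j$. Since $v_{j+1}\ge\sigma_{2j+1}\sigma_{2j+2}v_j$, we have $u_{j+1}/u_j\ll\log^2j$. Include each element of $G_j$ in $E_j$ independently with probability $\delta_j=(\Lambda_j/(v_j|G_j|))^{1/2}$. Then

$$\delta_jv_j=(\Lambda_j/u_j)^{1/2},\qquad\delta_j|G_j|=(\Lambda_ju_j)^{1/2}.$$

Fix a translate of $-U_j$. The expected number of $e\in E_j$ in it is $O(\delta_jv_j)$. The expected number of $e\in E_{j+1}$ with $\bar e$ in it is $O(\delta_{j+1}v_{j+1}\log^2j)$. Both are at most $2^{-j}$. By Lemma 1(a), both counts are at most $\log^2j$, except with probability $\exp(-\Omega(j\log^2j))$.

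Doubling is a bijection of $G_j$, since every $m_i$ is odd. Therefore

$$\mathbb E|\mathcal L_j(\beta)|\le\delta_j^2|G_j||U_j|+\delta_j|U_j|\ll\Lambda_j,\qquad
\mathbb E|\mathcal L_j^+(\beta)|=\delta_{j+1}\delta_j|G_{j+1}||U_j|\ll\Lambda_j\log j.$$

By Lemma 1(a), neither set contains $\lceil j\log^4j\rceil$ disjoint pairs, except with probability $2\exp(-j\log^4j)$. If this holds, and the bounds of the previous paragraph hold for all translates, then both sets have size $O(j\log^6j)$. This gives (a).

The count in (b) has mean $\delta_j^2(|G_j|-1)|Z_j|\ge\Lambda_j/4$. By Lemma 1(b) with $\Delta=2$, it is at least $\Lambda_j/8\ge j$, except with probability $\exp(-\Omega(j\log^2j))$.

All these failure probabilities remain summable in $j$ after multiplication by $|G_j|$. The Borel–Cantelli lemma completes the proof. ∎

Fix such sets $E_j$ from now on.

## 6. The construction

### Digits and carries

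Put

$$q_{2j-1}=q_{2j}=p_j,\quad B_i=q_im_i,\quad W_i=\prod_{l<i}B_l,\quad M_j=W_{2j+1},\quad D_j=B_{2j+1}B_{2j+2}.$$

Thus $M_{j+1}=D_jM_j$, and by (2),

$$j^3\ll\log M_j\ll j^{3+2\varepsilon}. \tag{4}$$

For $x\in V_j$, $e\in G_j$, $f\in\prod_{i\le2j}\{0,\dots,\ell_i\}$ and $y\in\mathbb N$, define

$$[x,e,f,y]_j=\sum_{i\le2j}\big(x_i+q_i(e_i+f_i)\big)W_i+yM_j.$$

The coefficient of $W_i$ is at most $2(B_i-1)$. So the terms with $i<k$ add up to less than $2W_k$.

Given $j$, write $n\in\mathbb N$ uniquely as

$$n=\sum_{i\le2j}(\alpha_i+q_i\beta_i)W_i+\gamma M_j,\qquad\alpha\in V_j,\ \beta\in G_j,\ \gamma\in\mathbb N. \tag{5}$$

For $e,e'\in G_j$, let $z=\beta-e-e'\in G_j$. Define $\kappa_0=0$ and $\kappa_i\in\{0,1,2\}$ by

$$z_i+e_i+e_i'=\beta_i+m_i\kappa_i.$$

Both $z$ and $\kappa$ depend only on $\beta,e,e'$.

**Lemma 7.** *We have $[x,e,f,y]_j+[x',e',f',y']_j=n$ if and only if there is $c\in\{0,1,2\}^{2j}$ such that, over the integers,*

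$$x_i+x_i'+\kappa_{i-1}=\alpha_i+q_ic_i\quad(1\le i\le2j), \tag{6}$$

$$f+f'=z-c,\qquad y+y'=\gamma-\kappa_{2j}. \tag{7}$$

*Proof.* Suppose the sum is $n$, and add in the mixed radix $q_1,m_1,q_2,m_2,\dots$. If the carry into the $q_i$-place is $\kappa_{i-1}$, then (6) holds with an outgoing carry $c_i\le2$. The next place gives $f_i+f_i'+c_i\equiv z_i\pmod{m_i}$. Both sides lie in $[0,m_i)$, so they are equal, and the next carry is $\kappa_i$. Induction gives (6) and (7). The converse follows by substitution. ∎

### The random set

Let $j_0$ be large. For $j\ge j_0$, put

$$I_j=[p_j,4p_{j+1}D_j]\cap\mathbb N,\qquad H_j=\lceil\exp(j\log^2j)\rceil,\qquad\rho_j=j^{3\theta/2-1/4+3\varepsilon}.$$

A *tuple of stage $j$* is an element $\omega=(x,e,f,y)$ of $X_j\times E_j\times F_j\times I_j$. Its *value* is $a(\omega)=[x,e,f,y]_j$, and

$$p_jM_j\le a(\omega)<5p_{j+1}M_{j+1}. \tag{8}$$

A *cell of stage $j$* is an element of $P_j\times\{1,\dots,H_j\}\times E_j\times F_j\times I_j$. Cells of different stages are regarded as distinct.

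Make the following choices, all independently.

- For each $j$, choose a uniformly random function $h_j:X_j^-\to\{1,\dots,H_j\}$.
- Select each cell $(x^+,h,e,f,y)$ of stage $j$ with probability $\rho_j\nu(f)y^{-1/2}$. This is at most $1$ by (2).

The *cell of* a tuple $(x,e,f,y)$ of stage $j$ is $(x^+,h_j(x^-),e,f,y)$. A tuple is *selected* if its cell is. Let $A_0$ be the set of values of selected tuples.

A *representation* of $n$ will mean an ordered pair of selected tuples whose values add up to $n$.

## 7. Two summands from the same stage

**Proposition 8.** *Almost surely, the following hold for all large $j$.*

*(a) Every $n$ has $O(j^{3\theta+11\varepsilon})$ representations with both tuples of stage $j$.*

*(b) If $4p_jM_j\le n<4p_{j+1}M_{j+1}$, then $r_{A_0}(n)\gg j^{3\theta+2\varepsilon}$.*

*Proof.* Condition on all the functions $h_i$. By (8), we may assume $n<10p_{j+1}M_{j+1}$. Define a multigraph $\mathcal G_n$ on the cells of stage $j$. For each ordered pair of stage-$j$ tuples with values adding up to $n$, it has one edge joining their cells. The selected edges correspond to the representations in (a).

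Expand $n$ as in (5). A *frame* is a quadruple $(e,e',x,x')$ with $(e,e')\in\mathcal L_j(\beta)$ and $x,x'\in X_j$ satisfying (6) for some $c$. A frame determines $z$, $\kappa$ and $c$. By Lemma 7 and (3), the edges correspond exactly to a frame together with a solution of (7) in $f,f'\in F_j$ and $y,y'\in I_j$.

By Lemma 6(a) and (X1), there are at most $j^{1+2\varepsilon}$ frames. At most $j^{2\varepsilon}$ have a given $e$, and likewise for $e'$.

*Degrees.* A frame and the cell of one of the two tuples determine the edge, by (7). So every vertex lies in at most $\Delta=2j^{2\varepsilon}$ edges.

*The number of different graphs.* The graph $\mathcal G_n$ is determined by $(\beta,\gamma,\alpha_{2j-1},\alpha_{2j})$ together with the list, over all frames, of the records

$$\big(e,\ e',\ c,\ h_j(x^-),\ h_j(x'^-),\ x^+,\ x'^+\big).$$

By (2), the first item has $\exp(O(j^{2+2\varepsilon}))$ possibilities. Given it and $e,e'$, there are at most $18$ possibilities for $(x^+,x'^+)$, by (6) and (X4). So each record has $\exp(O(j\log^2j))$ possibilities. As $n$ varies, the number of different graphs $\mathcal G_n$ is therefore at most

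$$\exp\big(O(j^{2+2\varepsilon}\log^2j)\big)\le\exp(j^{2+3\varepsilon}). \tag{9}$$

We take union bounds over these graphs instead of over $n$.

*Proof of (a).* We have $\sum_{y+y'=u}(yy')^{-1/2}\ll1$ uniformly in $u$, the sum being over positive integers. By Lemma 5(b), the non-loop edges of a frame contribute $O(\rho_j^2j^{-1/2})$ to the expected number of selected edges. Each frame gives at most one loop. So the expectation is

$$O\big(j^{1+2\varepsilon}\rho_j^2j^{-1/2}\big)=O(j^{3\theta+8\varepsilon}).$$

Apply Lemma 1(a) with $t=\lceil j^{3\theta+9\varepsilon}\rceil$. There are $O(j^{3\theta+11\varepsilon})$ selected edges, except with probability $\exp(-t)$. Since $3\theta\ge2$, this probability is summable in $j$ after multiplication by (9).

*Proof of (b).* Here $4p_j\le\gamma<4p_{j+1}D_j$. By Lemma 6(b) and (X1), at least $j$ frames have $e\ne e'$ and $z\in Z_j$. They give no loops. For such a frame put $u=\gamma-\kappa_{2j}$. Every integer $y\in[u/3,2u/3]$ has $y,u-y\in I_j$, and these values contribute $\gg1$ to $\sum(yy')^{-1/2}$.

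By Lemma 5(c), the expected number of selected non-loop edges is therefore

$$\gg j\rho_j^2j^{-1/2}=j^{3\theta+6\varepsilon}.$$

By Lemma 1(b), there are $\gg j^{3\theta+6\varepsilon}$ selected edges, except with probability $\exp(-\Omega(j^{3\theta+4\varepsilon}))$. This too is summable after multiplication by (9).

Finally, suppose $(\omega,\omega')$ gives an edge. Every stage-$j$ tuple with the same value as $\omega$ also gives an edge with $\omega'$, so there are at most $\Delta$ such tuples. The same holds for $\omega'$. Each ordered pair of integers thus accounts for at most $\Delta^2$ edges, and (b) follows. ∎

## 8. Summands from consecutive stages

**Proposition 9.** *Almost surely, for all large $j$, every $n$ has $O(j^{3\theta+11\varepsilon})$ representations $(\omega,\omega')$ with $\omega$ of stage $j+1$ and $\omega'$ of stage $j$.*

*Proof.* Condition on all the $h_i$, and assume $n<10p_{j+2}M_{j+2}$. Define a multigraph as before. It is now bipartite, between the cells of stages $j+1$ and $j$.

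Write $k=2j+1$, $p=p_{j+1}$, $B=B_k$ and $D=D_j=p^2m_km_{k+1}$. A tuple $(x,e,f,y)$ of stage $j+1$ has value $[x^-,\bar e,\bar f,\tilde y]_j$, where

$$\tilde y=x_k+p(e_k+f_k)+B\big(x_{k+1}+p(e_{k+1}+f_{k+1})\big)+Dy. \tag{10}$$

Given $e$, the number $\tilde y$ determines $x^+,f_k,f_{k+1}$ and $y$, by uniqueness of mixed-radix expansions.

Expand $n$ as in (5). A frame is now a quadruple $(e,e',x^-,x')$ with $(e,e')\in\mathcal L_j^+(\beta)$, $x^-\in X_{j+1}^-$ and $x'\in X_j$, such that $x^-$ and $x'$ satisfy (6). Here $z$ and $\kappa$ are computed from $\bar e$ and $e'$. By Lemma 7 and (3), the edges correspond to a frame together with a choice of $x^+,f,y,f',y'$ satisfying

$$\bar f+f'=z-c,\qquad\tilde y+y'=\gamma-\kappa_{2j}. \tag{11}$$

By Lemma 6(a) and (X2), there are at most $j^{1+2\varepsilon}$ frames, and at most $j^{2\varepsilon}$ with a given $e$ or a given $e'$. A frame and either cell determine the edge, by (10) and (11). So all degrees are at most $j^{2\varepsilon}$.

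The graph is determined by $\beta$, $\gamma$, the last $4K^2$ coordinates of $\alpha$, and the list of records

$$\big(e,\ e',\ c,\ h_{j+1}(x^-),\ h_j(x'^-),\ x'^+\big).$$

By (X2), $x'^+$ has $O(1)$ possibilities given the preceding data. Hence (9) again bounds the number of different graphs.

It remains to bound the expected number of selected edges. Fix a frame and $f_k,f_{k+1}$. By (10) and (11),

$$y'=\text{constant}-x_k-Bx_{k+1}-Dy.$$

We estimate $\sum y'^{-1/2}$ over the pairs $(x^+,y)\in P_{j+1}\times I_{j+1}$ for which $y'\in I_j$.

For each of the at most $3p$ choices of $x^+$, the values $y'$ lie in a progression of difference $D$ and are at most $4pD$. So the terms with $y'>D$ contribute at most

$$3p\sum_{t=1}^{4p}(tD)^{-1/2}\ll p^{3/2}D^{-1/2}.$$

By (X4), at most six pairs $(x^+,y)$ give any one value of $x_{k+1}+B_{k+1}y$. Hence at most twelve pairs put $y'$ in any given interval of $B$ consecutive integers. So the terms with $y'\le D$ contribute

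$$\ll1+\sum_{t=1}^{D/B}(tB)^{-1/2}\ll1+(m_{k+1}/m_k)^{1/2}\ll1.$$

Since $y\ge p$, it follows that

$$\sum_{x^+,y}(yy')^{-1/2}\ll pD^{-1/2}+p^{-1/2}\ll(m_km_{k+1})^{-1/2}.$$

The sum of $g(f_k)g(f_{k+1})$ over all $f_k,f_{k+1}$ is $O((m_km_{k+1})^{1/2})$. The sum of $\nu(\bar f)\nu(f')$ subject to (11) is $O(j^{-1/2})$, by Lemma 5(b). Each frame therefore contributes $O(\rho_j\rho_{j+1}j^{-1/2})$, and the total expectation is $O(j^{3\theta+8\varepsilon})$. We conclude exactly as in Proposition 8(a). ∎

## 9. Summands from distant stages

**Proposition 10.** *Almost surely, for all large $j$, every $n$ has $O(j^{2+3\varepsilon})$ representations $(\omega,\omega')$ with $\omega$ of stage $j$ and $\omega'$ of stage at most $j-2$.*

*Proof.* By (4) and (8), only $\exp(O(j^{3+2\varepsilon}))$ values of $n$ need be considered. Write $\omega=(x,e,f,y)$.

*Step 1: only $O(1)$ selected cells can be the cell of $\omega$.*

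For fixed $(x^+,y)$, the expected number of selected stage-$j$ cells with these entries is at most

$$H_j|G_j|^2\rho_jy^{-1/2}\le y^{-1/3},$$

because $y\ge\exp(j^2)$. By Lemma 1(a), the probability that some $(x^+,y)$ occurs in ten selected cells is at most $3p_j\sum_{y\ge p_j}y^{-10/3}$. This is summable in $j$. So almost surely, for large $j$, each $(x^+,y)$ occurs in at most nine selected cells.

By (8), $a(\omega')<5p_{j-1}M_{j-1}\le W_{2j}$. The terms of $a(\omega)$ with $i<2j$ add up to less than $2W_{2j}$. Thus $n$ leaves at most three possibilities for the integer

$$x_{2j}+p_j(e_{2j}+f_{2j})+B_{2j}y.$$

Each possibility determines $x_{2j}$ and leaves at most two choices for $y$. By (X4), the pair $(x^+,y)$ lies in a set of size at most $36$ depending only on $n$ and $j$. Let $\mathcal S_n$ be the set of selected stage-$j$ cells whose entries $(x^+,y)$ lie in this set. Then $|\mathcal S_n|\le324$.

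*Step 2: there are few candidates for $x^-$.*

Call $u\in X_j^-$ a *candidate for $n$* if $a(\omega)+a(\omega')=n$ for some stage-$j$ tuple $\omega$ with $x^-=u$, selected or not, and some selected tuple $\omega'$ of stage at most $j-2$. Put

$$J=18^j|G_j|^4=\exp(O(j\log j)).$$

We show that almost surely, for large $j$, every $n$ has at most $J^3$ candidates.

Let $\omega'=(x',e',f',y')$ have stage $i\le j-2$. Since $y'<B_{2i+1}B_{2i+2}B_{2i+3}$, we can expand

$$y'M_i=\sum_{l=2i+1}^{2i+3}(x_l^*+q_le_l^*)W_l,\qquad0\le x_l^*<q_l,\quad0\le e_l^*<m_l.$$

Append these digits to $x'$ and $e'$, and pad all vectors with zeros. This writes $a(\omega')=[x^*,e^*,f^*,0]_j$.

Put $w=x^*_{2i+2}$. Replacing this coordinate of $x^*$ by zero gives an element of $X_i\times L^{j-i}$. Also $y'\ge B_{2i+1}w\ge w^2$.

Fix $n,i,w$. There are at most $|G_j|^4$ choices of $e,f,e^*,f^*$. By Lemma 7, each choice determines $y$ and the sum $x+x^*$ in $V_j$. By (X3), at most $J$ pairs of tuples $(\omega,\omega')$ with these $i,w$ have values adding up to $n$. In each such pair, $\omega'$ is selected with probability at most $\rho_j/\max(1,w)$.

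Condition on all the hash functions, and consider the cells of all tuples $\omega'$ arising in this way, over all $i$ and $w$. The expected number of these cells that are selected is at most

$$jJ\rho_j(2+\log p_j)\le J^2/8.$$

By Lemma 1(a), at most $J^2$ are selected, except with probability $\exp(-J^2)$. A cell determines $i$ and $w$, so it occurs in at most $J$ pairs. The claim follows from a union bound over $n$ and the Borel–Cantelli lemma.

*Step 3: the hash function eliminates almost all candidates.*

Neither $\mathcal S_n$ nor the set of candidates depends on $h_j$. Condition on all the random choices except $h_j$, and suppose the bounds of Steps 1 and 2 hold.

Say that a candidate $u$ *survives* if $h_j(u)$ is the second entry of a cell in $\mathcal S_n$. Candidates survive independently, and the expected number of survivors is at most

$$324J^3/H_j\le\exp(-j).$$

By Lemma 1(a), the probability of at least $\lceil j^{2+3\varepsilon}\rceil$ survivors is at most $\exp(-j^{3+3\varepsilon})$. This is summable in $j$ after a union bound over $n$.

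In any representation under consideration, $\omega$ is determined by a survivor and a cell of $\mathcal S_n$. So there are $O(j^{2+3\varepsilon})$ choices for $\omega$, and each determines $a(\omega')$.

It remains to check that an integer is the value of only $O(1)$ selected tuples. By (8), they come from at most two stages. At a large stage $i$, the value leaves $O(1)$ possibilities for $(x^+,y)$, and hence for the selected cell, by the argument of Step 1. The cell and the value determine $\sum_lx_lW_l$, and so determine the tuple. The finitely many remaining stages contain finitely many tuples. ∎

## 10. Proof of the theorem

Fix an outcome for which Propositions 8, 9 and 10 hold, and let $n$ be large.

If $j$ is the larger of the two stages in a representation of $n$, then (8) gives

$$p_jM_j\le n<10p_{j+1}M_{j+1}.$$

At most two values of $j$ satisfy this, and by (4) they are $O((\log n)^{1/3})$. The three propositions give

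$$r_{A_0}(n)\ll(\log n)^{\theta+11\varepsilon/3}.$$

For the lower bound, choose $j$ with $4p_jM_j\le n<4p_{j+1}M_{j+1}$. Proposition 8(b) gives $r_{A_0}(n)\gg j^{3\theta+2\varepsilon}$, while $(\log n)^\theta\ll j^{3\theta+2\theta\varepsilon}$ by (2) and (4). Since $\theta<1$, there is an $n_0$ such that $r_{A_0}(n)\ge(\log n)^\theta$ for all $n>n_0$.

Put $A=A_0\cup\{0,1,\dots,n_0\}$. Then $A+A=\mathbb N$ and $0\le r_A(n)-r_{A_0}(n)\le2(n_0+1)$. Hence

$$(\log n)^\theta\le r_A(n)\le(\log n)^{\theta+4\varepsilon}$$

for all large $n$. As $\varepsilon$ was arbitrarily small, the theorem follows. ∎

## References

1. B. Bukh, Random algebraic construction of extremal graphs, *Bull. London Math. Soc.* 47 (2015), 939–945.
2. B. Bukh and D. Conlon, Rational exponents in extremal graph theory, *J. Eur. Math. Soc.* 20 (2018), 1747–1757.
3. Y.-G. Chen, On the Erdős–Turán conjecture, *C. R. Math. Acad. Sci. Paris* 350 (2012), 933–935.
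4. Y. Ding, Y.-C. Sun and L. Zhao, An improved upper bound on the Ruzsa number, arXiv:2607.06167.
5. P. Erdős, On a problem of Sidon in additive number theory, *Acta Sci. Math. (Szeged)* 15 (1954), 255–259.
6. P. Erdős, Problems and results in additive number theory, in *Colloque sur la Théorie des Nombres (Bruxelles, 1955)*, 1956, 127–137.
7. P. Erdős and C. A. Rogers, Covering space with convex bodies, *Acta Arith.* 7 (1962), 281–285.
8. P. Erdős and P. Tetali, Representations of integers as the sum of $k$ terms, *Random Structures Algorithms* 1 (1990), 245–261.
9. P. Erdős and P. Turán, On a problem of Sidon in additive number theory, and on some related problems, *J. London Math. Soc.* 16 (1941), 212–215.
10. W. Feller, *An Introduction to Probability Theory and Its Applications*, Vol. II, 2nd ed., Wiley, 1971.
11. V. Jain, H. T. Pham, M. Sawhney and D. Zakharov, An explicit economical additive basis, arXiv:2405.08650.
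12. S. Janson, T. Łuczak and A. Ruciński, *Random Graphs*, Wiley, 2000.
13. S. Lang, *Algebra*, revised 3rd ed., Springer, 2002.
14. I. Z. Ruzsa, A just basis, *Monatsh. Math.* 109 (1990), 145–151.
15. C. Táfula, Representation functions with prescribed rates of growth, arXiv:2405.01530.
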